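\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\defi}{def}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\step}[2]{\medskip\noindent\textit{Step #1. #2.}\ }

\begin{document}

\title[The weighted critical $p$-Laplace equation]{On the weighted critical $p$-Laplace equation: optimal symmetry range, isoperimetry, and stability}
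\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35B33, 35J92, 49Q20; Secondary 26D10, 35B06}
\keywords{Caffarelli--Kohn--Nirenberg inequalities, symmetry breaking, weighted isoperimetric inequality, quantitative estimates, anisotropic $p$-Laplacian}

\begin{abstract}
For every $p>1$ and every dimension $n\ge 2$, we find the exact range of parameters in which the extremals of the $L^p$ Caffarelli--Kohn--Nirenberg inequality are radial. This extends to all $p$ the description of the extremals given by Dolbeault, Esteban \& Loss for $p=2$.

The main step is a proof of the conjecture that, for power weights on volume and perimeter, centered balls are isoperimetric whenever they are stable and the isoperimetric constant is positive. We also prove a quantitative form of this inequality, whose optimal exponent is $2$ below the threshold and $4$ at the threshold. Finally, we show that the symmetry range can be strictly smaller for smooth, uniformly convex norms.
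\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $n\ge2$ and $p>1$. The weighted critical $p$-Laplace equation is
\begin{equation}\label{eq:pde}
\diver\big(|x|^{-ap}|\nabla u|^{p-2}\nabla u\big)+|x|^{-bq}u^{q-1}=0\quad\text{in }\R^n,
\end{equation}
where
\begin{equation}\label{eq:param}
a<\frac{n-p}{p},\qquad a\le b<a+1,\qquad p(1+a-b)<n,\qquad q\coloneqq\frac{np}{n-p(1+a-b)}.
\end{equation}
It is the Euler--Lagrange equation of the inequality of Caffarelli, Kohn \& Nirenberg~\cite{ckn}, which states that
\begin{equation}\label{eq:ckn}
S_{a,b}\coloneqq\inf_{u\in\mathcal D^{1,p}_{a,b}\setminus\{0\}}\frac{\||x|^{-a}\nabla u\|_{L^p(\R^n)}}{\||x|^{-b}u\|_{L^q(\R^n)}}>0 .
\end{equation}
Here $\mathcal D^{1,p}_{a,b}$ consists of the functions in $W^{1,p}_{\loc}(\R^n\setminus\{0\})$ for which both norms are finite. A function attaining the infimum is called an \emph{extremal}. Up to a factor, non-negative extremals are solutions to~\eqref{eq:pde} of least energy.

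It is convenient to replace $(a,b)$ by
\begin{equation}\label{eq:Nalpha}
N\coloneqq\frac{n}{1+a-b}\ge n\qquad\text{and}\qquad\alpha\coloneqq\frac{n-p-ap}{N-p}>0,
\end{equation}
so that $N>p$ and $q=Np/(N-p)$. For radial functions, the substitution $\rho=|x|^\alpha$ turns~\eqref{eq:ckn} into the radial Sobolev inequality in the real dimension $N$. By the theorem of Bliss~\cite{bliss}, see also~\cite{talenti}, the minimizers among radial functions are exactly the \emph{bubbles}
\begin{equation}\label{eq:bubble}
c\,U(\lambda x),\quad c\neq0,\ \lambda>0,\qquad\text{where}\quad U(x)\coloneqq\Big(1+|x|^{\frac{\alpha p}{p-1}}\Big)^{-\frac{N-p}{p}}.
\end{equation}
The aim of this paper is to decide, for all parameters in~\eqref{eq:param}, whether the bubbles are the extremals.

\subsection{The symmetry problem: a short review.}

Without weights, the picture is complete. The extremals were found by Aubin~\cite{aubin} and Talenti~\cite{talenti}, and Cordero-Erausquin, Nazaret \& Villani~\cite{cnv} characterized them when the gradient is measured in an arbitrary norm $H$. For smooth, uniformly convex $H$, positive energy solutions were classified by Ciraolo, Figalli \& Roncoroni~\cite{cfr}. Antonini, Ciraolo \& Gatti~\cite{acg}, whose work is our starting point, obtained this classification and a stability estimate from an integral inequality for a $P$-function. They asked whether the energy assumption can be dropped. This has since been done by Zhang~\cite{zhang} for the Euclidean norm and by Le~\cite{le} in the anisotropic case.

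With weights, symmetry may fail. For $p=2$ this was discovered by Catrina \& Wang~\cite{cw}. Felli \& Schneider~\cite{fs} then showed that the bubbles are unstable unless
\begin{equation}\label{eq:FS}
\alpha^2(N-1)\le n-1 .
\end{equation}
After many partial results, Dolbeault, Esteban \& Loss~\cite{del} proved that~\eqref{eq:FS} is sufficient for symmetry when $p=2$. Their theorem covers all positive energy solutions.

For general $p$, symmetry breaking was studied by Byeon \& Wang~\cite{bw}, Smets \& Willem~\cite{sw}, and Caldiroli \& Musina~\cite{cm}. In the variables~\eqref{eq:Nalpha}, the necessary condition for symmetry found in~\cite{cm} is again~\eqref{eq:FS}. In the positive direction, Horiuchi~\cite{horiuchi} treated $a\ge0$, and Alvino, Brock, Chiacchio, Mercaldo \& Posteraro~\cite{abcmp} covered a part of the region $a<0$. Ciraolo \& Corso~\cite{cc} classified positive energy solutions, also in a part of the range~\eqref{eq:FS}, by integral identities of the kind used in~\cite{acg,cfr}.

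Such identities contain a curvature term, which is non-negative only if $\alpha^2(N-2)\le n-2$. For $N>n$, this is strictly stronger than~\eqref{eq:FS}. In~\cite{del} the gap is closed by an integration on spheres, which relies on the splitting of the Dirichlet integral into a radial and an angular part. There is no such splitting for $p\ne2$ and, to the best of our knowledge, the sufficiency of~\eqref{eq:FS} has remained open.

\subsection{The isoperimetric setting.}

Given $\alpha>0$ and $N\ge n$, we set
\[
k\coloneqq\alpha(N-1)-(n-1),\qquad l\coloneqq\alpha N-n,
\]
and
\[
d\mu\coloneqq|x|^l\,dx,\qquad P(E)\coloneqq\int_{\partial^*E\setminus\{0\}}|x|^k\,d\mathcal H^{n-1},\qquad Du\coloneqq|x|^{1-\alpha}\nabla u .
\]
Sets are measurable and are identified up to null sets. We put $P(E)=+\infty$ if $E$ does not have locally finite perimeter in $\R^n\setminus\{0\}$. When $\alpha$ and $N$ are given by~\eqref{eq:Nalpha}, the quotient in~\eqref{eq:ckn} equals $\|Du\|_{L^p(\mu)}/\|u\|_{L^q(\mu)}$.

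The ball centered at the origin with measure $s$ has perimeter
\[
I(s)\coloneqq|\Sp^{n-1}|^{\frac1N}(\alpha Ns)^{\frac{N-1}{N}} .
\]
For $0<\mu(E)<+\infty$, let $E^\star$ be the centered ball with $\mu(E^\star)=\mu(E)$. The deficit and the asymmetry of $E$ are
\[
\defi(E)\coloneqq\frac{P(E)}{P(E^\star)}-1\qquad\text{and}\qquad\cA(E)\coloneqq\frac{\mu(E\triangle E^\star)}{\mu(E)} .
\]
If $u\ge0$ and $\mu(\{u>\tau\})<+\infty$ for all $\tau>0$, we denote by $u^\star$ the radially non-increasing function which is equimeasurable with $u$ with respect to $\mu$.

The pairs $(k,l)$ obtained in this way are those with $k<l+1$ and $nk\ge(n-1)l$. The other pairs with $l>-n$ are already understood: centered balls are isoperimetric if $k\ge l+1$, and the isoperimetric constant vanishes if $nk<(n-1)l$, see~\cite{abcmp}. Condition~\eqref{eq:FS} reads
\[
(l+1-k)(k+n-1)\le n-1,
\]
and it says that centered balls are stable. That they are then isoperimetric was conjectured by D\'iaz, Harman, Howe \& Thompson~\cite{dhht} in the plane, and in~\cite{abcmp} in every dimension. A proof was announced in~\cite{dgh}, whose authors later reported a gap. We also recall a preprint of McGillivray on the planar case, and we make no claim of priority for $n=2$.

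\subsection{Main results.}

Our first theorem solves the symmetry problem for the extremals.

\begin{theorem}\label{th:ckn}
Let $n\ge2$ and $p>1$, and let $(a,b)\ne(0,0)$ satisfy~\eqref{eq:param}.
\begin{enumerate}
\item If~\eqref{eq:FS} holds, then the extremals of~\eqref{eq:ckn} are exactly the bubbles~\eqref{eq:bubble}.
\item If~\eqref{eq:FS} fails, then $S_{a,b}$ is strictly smaller than the infimum among radial functions.
\end{enumerate}
\end{theorem}

The second assertion is the known one~\cite{cm,fs}, and we include its short proof. The threshold does not depend on $p$ because it is the threshold of the isoperimetric problem.

\begin{theorem}\label{th:iso}
Let $N\ge n\ge2$ and $\alpha>0$. The inequality
\begin{equation}\label{eq:iso}
P(E)\ge I(\mu(E))
\end{equation}
holds for every $E$ with $0<\mu(E)<+\infty$ if and only if~\eqref{eq:FS} is satisfied. In that case, unless $(N,\alpha)=(n,1)$, equality holds only for balls centered at the origin.
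\end{theorem}

As in~\cite{abcmp,talenti}, an isoperimetric inequality gives a P\'olya--Szeg\H{o} principle.

\begin{corollary}\label{cor:ps}
Let $N\ge n\ge2$ and $\alpha>0$ satisfy~\eqref{eq:FS}, with $(N,\alpha)\ne(n,1)$, and let $p>1$. Suppose that $u\in W^{1,p}_{\loc}(\R^n\setminus\{0\})$ is non-negative, that $|Du|\in L^p(\mu)$, and that $\mu(\{u>\tau\})<+\infty$ for all $\tau>0$. Then
\[
\|Du^\star\|_{L^p(\mu)}\le\|Du\|_{L^p(\mu)},
\]
with equality only if $u=u^\star$.
\end{corollary}

In particular, in this range the non-negative extremals of every interpolation inequality
\[
\|u\|_{L^{r_1}(\mu)}\le C\,\|Du\|_{L^p(\mu)}^{\vartheta}\,\|u\|_{L^{r_2}(\mu)}^{1-\vartheta},\qquad 0<\vartheta<1,\quad r_2<+\infty,
\]
are radial. For $p=2$ and $r_1=2(r_2-1)$, this was proved by Dolbeault, Esteban, Loss \& Muratori~\cite{delm}.

Next, we give quantitative versions of these results.

\begin{theorem}\label{th:stab}
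Let $N>n\ge2$ and $\alpha>0$ satisfy~\eqref{eq:FS}. Set $j=1$ if the inequality in~\eqref{eq:FS} is strict, and $j=2$ otherwise. There exists $C=C(n,N,\alpha)$ such that
\begin{equation}\label{eq:stab-set}
\cA(E)^{2j}\le C\defi(E)\qquad\text{whenever } 0<\mu(E)<+\infty,
\end{equation}
and the exponent $2j$ cannot be lowered. Moreover, if $p,a,b$ satisfy~\eqref{eq:param} and~\eqref{eq:Nalpha}, then every non-negative $u\in\mathcal D^{1,p}_{a,b}$ with $\|u\|_{L^q(\mu)}=1$ satisfies
\begin{equation}\label{eq:stab-fun}
\big\|u^q-(u^\star)^q\big\|_{L^1(\mu)}^{\max\{2j,p\}}\le C(n,p,a,b)\left(\|Du\|^p_{L^p(\mu)}-S_{a,b}^p\right).
\end{equation}
\end{theorem}

For the inequality~\eqref{eq:ckn} with $p=2$, a quartic degeneracy at the threshold was found by Frank \& Peteranderl~\cite{fp}.

The unweighted results of~\cite{acg,cfr,cnv,le} have the same form for all smooth, uniformly convex norms. This is no longer true of Theorem~\ref{th:ckn}. For $n\ge3$, let
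\[
\tau_n\coloneqq\frac{4(n-1)^2}{(2n-1)\log(2n-1)} .
\]

\begin{theorem}\label{th:anis}
Let $n\ge3$. Then $\tau_n<n-1$, and for every $\tau>\tau_n$ there is a norm $H\in C^\infty(\R^n\setminus\{0\})$, with $\nabla^2H^2$ positive definite, for which the following holds. Let $H_0$ be the dual norm and let $p>1$. If $\alpha^2(N-1)=\tau$ and $N$ is sufficiently large, then the infimum of
\[
\frac{\|H_0^{-a}H(\nabla u)\|_{L^p(\R^n)}}{\|H_0^{-b}u\|_{L^q(\R^n)}}
\]
over $\mathcal D^{1,p}_{a,b}\setminus\{0\}$ is strictly smaller than its infimum among functions of $H_0(x)$.
\end{theorem}

Let us describe the proof of Theorem~\ref{th:iso}. We symmetrize a minimizer and study the curve that generates its boundary. This is the scheme of Morgan \& Pratelli~\cite{mp} and of Chambers~\cite{chambers}, and it was also followed in~\cite{dgh}. The new ingredient is a monotone quantity. Without weights, the difference of the two principal curvatures, multiplied by a power of the distance from the axis, is the classical first integral of the Delaunay surfaces. With weights, its derivative has no sign. We recover a sign by subtracting an explicit function of the angle between the normal and the radial direction, see Proposition~\ref{prop:ident}. No convexity of the curve is needed.

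The same identity yields~\eqref{eq:stab-set}, once it is combined with the selection principle of Cicalese \& Leonardi~\cite{cl} and a smoothed asymmetry as in~\cite{bdv}.

\subsection{Open problems.}

Our method concerns minimizers. Unlike~\cite{del}, it does not classify solutions of higher energy.

\begin{problem}
Let $p\ne2$ and $a<b$, and assume~\eqref{eq:FS}. Is every positive solution $u\in\mathcal D^{1,p}_{a,b}$ to~\eqref{eq:pde} a bubble?
\end{problem}

Theorem~\ref{th:anis} raises a second question.

\begin{problem}
For which norms $H$ is~\eqref{eq:FS} the exact symmetry range?
\end{problem}

\subsection{Structure of the paper.}

Section~\ref{sec:sym} collects the transformations that we use. Section~\ref{sec:ode} contains the analysis of generating curves. We prove Theorem~\ref{th:iso} in Section~\ref{sec:iso}, and Corollary~\ref{cor:ps} and Theorem~\ref{th:ckn} in Section~\ref{sec:class}. Theorems~\ref{th:stab} and~\ref{th:anis} are proved in Sections~\ref{sec:stab} and~\ref{sec:anis}.

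\section{Symmetries of the problem}\label{sec:sym}

From now on, we write
\[
m\coloneqq n-1,\quad\beta\coloneqq\alpha(N-1),\quad\gamma\coloneqq\alpha N=\alpha+\beta,\quad\sigma\coloneqq\frac\beta\gamma,\quad\delta\coloneqq\alpha(N-n)=\beta-m\alpha .
\]
Thus~\eqref{eq:FS} means that $\alpha\beta\le m$. Through $x=e^t\omega$ we identify $\R^n\setminus\{0\}$ with the cylinder $\R\times\Sp^m$. With respect to the product metric,
\[
d\mu=e^{\gamma t}\,dt\,d\omega\qquad\text{and}\qquad P(E)=\int_{\partial^*E}e^{\beta t}\,d\mathcal H^m .
\]
Centered balls are the sets $\{t<T\}$, and we put $B\coloneqq\{t<0\}$. We denote by $\theta\in[0,\pi]$ the distance of $\omega$ from the north pole $e_n$, and we call $\{\sin\theta=0\}$ the \emph{axis}.

The set $E^\sharp$ is obtained from $E$ by replacing each slice $\{\omega\mid(t,\omega)\in E\}$ with the cap centered at $e_n$ that has the same measure. We say that $E$ is \emph{symmetrized} if $E=E^\sharp$.

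\begin{lemma}\label{lem:sym}
Let $\mu(E)$ and $P(E)$ be finite.
\begin{enumerate}
\item The translate $E+\tau\coloneqq\{(t+\tau,\omega)\mid(t,\omega)\in E\}$ has measure $e^{\gamma\tau}\mu(E)$ and perimeter $e^{\beta\tau}P(E)$.
\item For $0<\lambda\le1$, let $\widetilde E\coloneqq\{(\lambda t,\omega)\mid(t,\omega)\in E\}$, and let $\widetilde\mu,\widetilde P,\widetilde I$ correspond to the parameters $(N,\alpha/\lambda)$. If $\nu=(\nu_t,\nu_\omega)$ is the outer normal of $E$, then
\[
\widetilde I\big(\widetilde\mu(\widetilde E)\big)=I(\mu(E))\quad\text{and}\quad
\widetilde P(\widetilde E)=\int_{\partial^*E}e^{\beta t}\sqrt{\nu_t^2+\lambda^2|\nu_\omega|^2}\,d\mathcal H^m\le P(E).
\]
\item We have $\mu(E^\sharp)=\mu(E)$ and $P(E^\sharp)\le P(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two points are changes of variables. For the third, we use the following fact~\cite{cps}, see also~\cite{mp}: for a set of finite Euclidean volume and perimeter, spherical symmetrization does not increase the perimeter in $\{|x|\in A\}$, for any Borel set $A\subseteq(0,+\infty)$. We apply it to the intersections of $E$ with large annuli and integrate the radial weight.
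\end{proof}

The necessity of~\eqref{eq:FS} comes from the next lemma, which is proved in Appendix~\ref{app}. We use the variable $\rho=|x|^\alpha$ and set
\[
\phi(\omega)\coloneqq\sqrt n\,\omega_n\qquad\text{and}\qquad\Xi\coloneqq\frac{m}{\alpha^2}-(N-1).
\]
Condition~\eqref{eq:FS} is equivalent to $\Xi\ge0$.

\begin{lemma}\label{lem:var}
The following hold as $\eps\to0$.
\begin{enumerate}
\item The sets $B^\eps\coloneqq\{\rho^N<1+N\eps\phi\}$ satisfy $\cA(B^\eps)=c|\eps|$ with $c>0$, and $\defi(B^\eps)=\frac12\Xi\eps^2+O(\eps^4)$.
\item Let $u$ be radial with $|Du|\in L^p(\mu)$, and let $\eta\in C^\infty_c((0,+\infty))$. There are functions $u_\eps$, equimeasurable with $u$ with respect to $\mu$, such that
\[
\int|Du_\eps|^p\,d\mu=\int|Du|^p\left\{1+\frac{p\eps^2}{2}\Big[(p-1)\eta'(\rho)^2+\Xi\,\frac{\eta(\rho)^2}{\rho^2}\Big]\right\}d\mu+O(\eps^4).
\]
\end{enumerate}
\end{lemma}

\section{Differential identities along generating curves}\label{sec:ode}

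\subsection{Generating curves and the relevant quantities.}

By a \emph{generating curve} we mean a smooth map $(t,\theta,\psi):[0,+\infty)\to\R^3$, together with a length $L\in(0,+\infty]$, such that
\begin{equation}\label{eq:curve}
\begin{gathered}
t'=-\sin\psi,\qquad\theta'=\cos\psi,\qquad\theta(0)=\psi(0)=0,\\
0<\theta<\pi\quad\text{and}\quad0\le\psi\le\pi\quad\text{in }(0,L),\\
\sin\theta(L)=\sin\psi(L)=0\quad\text{if }L<+\infty.
\end{gathered}
\end{equation}
Rotating the curve about the axis gives a hypersurface of the cylinder with unit normal $\nu=\cos\psi\,\partial_t+\sin\psi\,\partial_\theta$. Its principal curvatures are $\psi'$ and
\[
\kappa\coloneqq\cot\theta\,\sin\psi,
\]
the latter with multiplicity $m-1$. We use $\kappa$ also when $m=1$. We are interested in the equation
\begin{equation}\label{eq:cmc}
\psi'+(m-1)\kappa+\beta\cos\psi=h\coloneqq\Lambda(t)\,e^{\alpha t}\quad\text{in }(0,L),
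\end{equation}
where $\Lambda$ is a smooth function, whose derivative we denote by $\dot\Lambda$. We define
\[
Q\coloneqq\psi'-\kappa\qquad\text{and}\qquad W\coloneqq e^{(m-1)\alpha t}\sin^m\theta .
\]
Equation~\eqref{eq:cmc} is then equivalent to
\begin{equation}\label{eq:cmc2}
m\psi'=h+(m-1)Q-\beta\cos\psi .
\end{equation}
At $s=0$, and at $s=L$ if $L<+\infty$, the function $\sin\theta$ has a simple zero and $\sin\psi$ vanishes. Hence $Q$ is bounded near these points, and
\begin{equation}\label{eq:ends}
W\to0\quad\text{and}\quad WQ\to0\qquad\text{at the finite endpoints of }(0,L).
\end{equation}

Finally, assume that $\delta>0$. For $0<\psi<\pi$, we introduce the correctors
\[
G(\psi)\coloneqq\frac{\delta}{\sin^m\psi}\int_0^\psi\sin^{m+1}\xi\,d\xi\qquad\text{and}\qquad\chi(\psi)\coloneqq m\,G(\psi)\cot\psi .
\]
Both are positive in $(0,\pi/2)$ and extend smoothly to $\psi=0$, where
\begin{equation}\label{eq:G0}
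G=\frac{\delta}{m+2}\,\psi^2+O(\psi^4)\qquad\text{and}\qquad\chi=\frac{m\delta}{m+2}\,\psi+O(\psi^3).
\end{equation}
By construction,
\begin{equation}\label{eq:G}
\frac{dG}{d\psi}=\delta\sin\psi-\chi\qquad\text{and}\qquad mG\cos\psi=\chi\sin\psi\qquad\text{in }[0,\pi).
\end{equation}

\subsection{The identities and a rigidity result.}

\begin{proposition}\label{prop:ident}
Let $\delta>0$, and consider a generating curve that solves~\eqref{eq:cmc}. Set
\[
R\coloneqq\sin\psi\,\big[(m-\alpha\beta)\cos\psi-e^{\alpha t}\dot\Lambda(t)\big].
\]
Then, in $(0,L)$,
\begin{equation}\label{eq:id1}
(WQ)'=W\big[\delta\,\psi'\sin\psi+R\big].
\end{equation}
Moreover, where $\psi<\pi$, the function $Y\coloneqq W\big(Q-G(\psi)\big)$ satisfies
\begin{equation}\label{eq:id2}
Y'=\chi Y+W\big[\chi G+(m-1)\alpha\,G\sin\psi+R\big].
\end{equation}
\end{proposition}

\begin{proof}
From~\eqref{eq:curve} we compute
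\begin{gather*}
\kappa'=Q\cot\theta\cos\psi-\sin\psi\cos\psi,\qquad h'=-\big(\alpha h+e^{\alpha t}\dot\Lambda\big)\sin\psi,\\
W'=W\big[m\cot\theta\cos\psi-(m-1)\alpha\sin\psi\big].
\end{gather*}
By~\eqref{eq:cmc}, $Q=h-m\kappa-\beta\cos\psi$. We differentiate this relation and eliminate $h$ by means of~\eqref{eq:cmc2}. This gives
\begin{align*}
Q'&=-\alpha\sin\psi\,\big[m\psi'-(m-1)Q+\beta\cos\psi\big]-e^{\alpha t}\dot\Lambda\sin\psi\\
&\qquad-mQ\cot\theta\cos\psi+m\sin\psi\cos\psi+\beta\psi'\sin\psi\\
&=-\frac{W'}{W}\,Q+(\beta-m\alpha)\,\psi'\sin\psi+R,
\end{align*}
which is~\eqref{eq:id1}. By~\eqref{eq:G}, we have $mG\cot\theta\cos\psi=\chi\kappa$, and therefore
\begin{align*}
(WG)'&=W\big[(\delta\sin\psi-\chi)\psi'+\chi\kappa-(m-1)\alpha\,G\sin\psi\big]\\
&=W\big[\delta\,\psi'\sin\psi-\chi Q-(m-1)\alpha\,G\sin\psi\big].
\end{align*}
Subtracting this from~\eqref{eq:id1} and writing $WQ=Y+WG$, we obtain~\eqref{eq:id2}.
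\end{proof}

We use~\eqref{eq:id2} while $\psi\le\pi/2$, and~\eqref{eq:id1} afterwards.

\begin{proposition}\label{prop:rigid}
Let $\delta>0$ and $\alpha\beta=m$. Consider a generating curve that solves~\eqref{eq:cmc} with a constant $\Lambda>0$. Then one of the following holds:
\begin{itemize}
\item[(i)] $\psi\equiv0$ in $(0,L)$;
\item[(ii)] $m=1$, $L=+\infty$, and $0<\psi<\pi/2$ in $(0,+\infty)$; moreover $t\to-\infty$ and $\theta\to\pi/(2\alpha)$ as $s\to+\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
Under these assumptions, $R=0$ and $h>0$. Suppose that (i) fails, and let $s_1\in(0,L]$ be maximal such that $\psi<\pi/2$ in $[0,s_1)$. Then $\psi(s_0)>0$ for some $s_0\in(0,s_1)$.

In $(0,s_1)$ the coefficient $\chi$ is bounded and non-negative. The bracket in~\eqref{eq:id2} is non-negative there, and it is positive near $s_0$. Since $Y(0^+)=0$ by~\eqref{eq:ends}, the variation of constants formula shows that $Y$ is non-negative and non-decreasing in $(0,s_1)$, with $Y(s_0)>0$. In particular,
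\begin{equation}\label{eq:lower}
WQ\ge Y\ge Y(s_0)>0\quad\text{in }[s_0,s_1).
\end{equation}

We claim that $s_1=L$. Otherwise, $\psi(s_1)=\pi/2$ and $Q(s_1)>0$. At any point where $\psi\ge\pi/2$ and $Q>0$, equation~\eqref{eq:cmc2} gives $\psi'>0$, and then~\eqref{eq:id1} gives $(WQ)'\ge0$. By continuation, $\psi$ is strictly increasing and $WQ\ge(WQ)(s_1)>0$ in the whole of $[s_1,L)$. By~\eqref{eq:ends}, this forces $L=+\infty$. But then~\eqref{eq:cmc2} yields $m\psi'\ge-\beta\cos\psi(s_1+1)>0$ for all $s\ge s_1+1$, which contradicts $\psi\le\pi$.

Thus $s_1=L$. By~\eqref{eq:ends} and~\eqref{eq:lower}, we have $L=+\infty$. Since $t$ is non-increasing, $W$ is bounded, and~\eqref{eq:lower} gives $Q\ge c>0$ for $s\ge s_0$. Hence, by~\eqref{eq:cmc2},
\[
(m\psi+\beta\theta)'\ge(m-1)c\quad\text{for }s\ge s_0.
\]
As $\psi$ and $\theta$ are bounded, we must have $m=1$.

Since $0\le\psi<\pi/2$, we have $\theta'-t'=\cos\psi+\sin\psi\ge1$, so $t\to-\infty$. For $m=1$, equation~\eqref{eq:cmc} shows that $\gamma e^{\beta t}\cos\psi-\Lambda e^{\gamma t}$ is constant. Letting $s\to+\infty$, we see that the constant is zero. Thus $h=\gamma\cos\psi$, and in particular $\psi\to\pi/2$. Now~\eqref{eq:cmc} reads $\psi'=\alpha\cos\psi=\alpha\theta'$. Therefore $\psi=\alpha\theta$, and (ii) follows.
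\end{proof}

\section{Weighted isoperimetric inequality}\label{sec:iso}

\subsection{Preliminary results.}

\begin{lemma}\label{lem:comp}
Let $N>n$. Every sequence of sets along which $\mu$ and $P$ are bounded has a subsequence that converges in $L^1(\mu)$. Moreover, $P$ is lower semicontinuous for this convergence.
\end{lemma}

\begin{proof}
Local compactness and lower semicontinuity are standard, so we only need to control the two ends of the cylinder. Clearly $\mu(\{t<-T\})\le Ce^{-\gamma T}$.

Let $E$ be a set of the sequence, let $Z_i\coloneqq\{i<t<i+1\}$, and let $v_i$ be the unweighted volume of $E\cap Z_i$. Then $v_i\le Ce^{-\gamma i}$. For large $i$, the relative isoperimetric inequality in $Z_i$ therefore gives $v_i^{(n-1)/n}\le Ce^{-\beta i}P(E)$. It follows that
\[
\mu(E\cap Z_i)\le Ce^{\gamma i}\,v_i^{\frac1n}\,v_i^{\frac{n-1}{n}}\le Ce^{(\gamma-\frac\gamma n-\beta)i}=Ce^{-\frac{\delta}{n}i}.
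\]
This bound is summable and is uniform along the sequence.
\end{proof}

We say that a set $E$ of finite measure and perimeter is an \emph{almost minimizer} with constant $C_0$ if
\begin{equation}\label{eq:almost}
P(E)\le P(F)+C_0\,\mu(E\triangle F)\quad\text{for every set }F\text{ of finite measure}.
\end{equation}
The weights are smooth and positive away from the origin. Hence, locally in $\R^n\setminus\{0\}$, such a set minimizes the Euclidean perimeter in balls of radius $r$ up to an error $Cr^n$. We quote the following facts from the regularity theory for these sets, see~\cite{tamanini} and also~\cite{maggi,morgan}. Here $\partial E$ is the closure of $\partial^*E$ in the cylinder.

\begin{lemma}\label{lem:reg}
\begin{enumerate}
\item The boundary of an almost minimizer is a hypersurface with H\"older continuous normal, outside a closed singular set. The singular set is empty for $n\le7$, and has Hausdorff dimension at most $n-8$ otherwise. Blow-ups at boundary points are perimeter minimizing cones, to which the same dimension bound applies. A point is regular if some blow-up at it is a half-space.
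\item Suppose that almost minimizers $E_i$, with a common constant, converge to $B$ in $L^1(\mu)$. Then, for large $i$, the set $E_i$ coincides in $\{|t|<2\}$ with $\{t<w_i(\omega)\}$, where $w_i\to0$ in $C^1(\Sp^m)$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem~\ref{th:iso}.}

If~\eqref{eq:FS} fails, so does~\eqref{eq:iso}, by Lemma~\ref{lem:var}. We assume~\eqref{eq:FS} and proceed in five steps.

\step{1}{Reduction to the threshold}
Let $\lambda\coloneqq(\alpha\beta/m)^{1/2}\le1$. The pair $(N,\alpha/\lambda)$ satisfies~\eqref{eq:FS} with equality. By point~(2) of Lemma~\ref{lem:sym}, inequality~\eqref{eq:iso} for this pair implies the one for $(N,\alpha)$, and equality for $E$ implies equality for $\widetilde E$.

If $N=n$, then $\alpha/\lambda=1$ and we are reduced to the Euclidean isoperimetric inequality. In this case equality forces $\widetilde E$ to be a Euclidean ball. If $\lambda<1$, it also forces $\nu_\omega=0$ almost everywhere, so the ball is centered. Hence, we may assume that $N>n$ and $\alpha\beta=m$.

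\step{2}{Existence and boundedness of minimizers}
By Lemma~\ref{lem:comp}, $P$ attains its minimum among the sets of measure $\mu(B)$. The minimum is positive, because the cylinder is connected and has infinite measure. We write it as $I_1\mu(B)^\sigma$. By translation in $t$,
\begin{equation}\label{eq:I1}
P(F)\ge I_1\,\mu(F)^\sigma\quad\text{for every set }F\text{ of finite measure}.
\end{equation}

It suffices to show that every minimizer $E$ equals $B$. By Lemma~\ref{lem:sym}, $E^\sharp$ is a minimizer too, and $E^\sharp=B$ implies $E=B$. So we assume that $E$ is symmetrized. Since $\mu(F)^\sigma\ge\mu(E)^{\sigma-1}\min\{\mu(E),\mu(F)\}$, inequality~\eqref{eq:I1} shows that $E$ satisfies~\eqref{eq:almost} with $C_0=I_1\mu(B)^{\sigma-1}$.

Let $v(\tau)\coloneqq\mu(E\cap\{t>\tau\})$. For almost every $\tau$,
\[
P(E\cap\{t<\tau\})+P(E\cap\{t>\tau\})=P(E)-2e^{-\alpha\tau}v'(\tau).
\]
We bound the first term from below by~\eqref{eq:almost}, and the second by~\eqref{eq:I1}. This gives $I_1v^\sigma\le C_0v-2e^{-\alpha\tau}v'$. As $v\to0$ and $\sigma<1$, we get $v'\le-cv^\sigma$ for large $\tau$, so $v$ vanishes at a finite level. We denote by $T$ the least number such that $E\subseteq\{t<T\}$.

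\step{3}{Regularity}
The singular set of $\partial E$ is invariant under the group $O(n-1)$ of isometries that fix the axis. Orbits off the axis have dimension $n-2$, so by Lemma~\ref{lem:reg} singular points can only lie on the axis.

A blow-up at such a point is an $O(n-1)$-invariant minimizing cone. For the same reason it is smooth off the axis, where its boundary is a union of circular cones with zero mean curvature. The only such cone is the hyperplane orthogonal to the axis. Thus the blow-up is a half-space, and there are no singular points.

By~\eqref{eq:I1}, $E$ minimizes $P-I_1\mu^\sigma$. Its first variation gives
\begin{equation}\label{eq:EL}
\diver_{\partial E}\nu+\beta\nu_t=\Lambda e^{\alpha t}\quad\text{on }\partial E,\qquad\Lambda\coloneqq\sigma I_1\mu(B)^{\sigma-1}>0 .
\end{equation}
By elliptic regularity, $\partial E$ is a smooth, properly embedded hypersurface of the cylinder.

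\step{4}{The generating curve}
Since the slices of $E$ are caps centered at $e_n$, the point $(T,e_n)$ belongs to $\partial E$. The outer normal there is $\partial_t$.

Let $\Pi$ be the product of $\R$ with a great circle through $e_n$. By symmetry, $\nu$ is tangent to $\Pi$ along $\partial E\cap\Pi$, and $\nu=\pm\partial_t$ on the axis. Thus $\partial E\cap\Pi$ is a properly embedded one-dimensional submanifold of $\Pi$, and its components are complete. We parametrize by arc length the component through $(T,e_n)$, starting from this point, and let $L\in(0,+\infty]$ be the first positive time at which it meets the axis.

Write $\nu=\cos\psi\,\partial_t+\sin\psi\,\partial_\theta$ along the curve, with $\psi$ continuous and $\psi(0)=0$. The characteristic function of $E$ is non-increasing in $\theta$. Hence $\sin\psi\ge0$, and so $0\le\psi\le\pi$, in $(0,L)$. We have obtained a generating curve in the sense of~\eqref{eq:curve}. By~\eqref{eq:EL}, it solves~\eqref{eq:cmc}, and Proposition~\ref{prop:rigid} applies.

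\step{5}{Conclusion}
In case (i), $\partial E$ contains the sphere $\{t=T\}$. Then $P(E)\ge P(\{t<T\})\ge I_1\mu(\{t<T\})^\sigma$, so $\mu(E)\ge\mu(\{t<T\})$. Since $E\subseteq\{t<T\}$, we conclude that $E=\{t<T\}=B$.

It remains to exclude case (ii), in which $n=2$ and the boundary reaches the origin. We show that it does so with a corner that can be cut. Here $t$ decreases strictly from $T$ to $-\infty$, so $E$ is the region between the curve and its mirror image. Let $\theta$ range over $(0,2\pi)$, and put $\theta_\infty\coloneqq\pi/(2\alpha)\le\pi$. From $\alpha\beta=1$ and $\delta>0$ we get $\beta>1$. Consequently,
\[
0\le\omega_*\coloneqq\beta(\pi-\theta_\infty)=\frac\pi2\big(1-(\beta-1)^2\big)<\frac\pi2 .
\]

The map $z=\beta^{-1}e^{\beta(t+i(\theta-\pi))}$ sends the strip $\{|\theta-\pi|<\pi/(2\beta)\}$ onto the half-plane $\{\operatorname{Re}z>0\}$, and it turns $P$ into Euclidean length. Near $z=0$, the complement of $E$ is the region between two arcs that issue from the origin, along which $\arg z\to\pm\omega_*$. Let $F_\eps$ be the union of $E$ with the part of this region where $\operatorname{Re}z<\eps$.

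In passing from $E$ to $F_\eps$, we remove boundary arcs of total length at least $2\eps/\cos\omega_*+o(\eps)$. We add a subset of a segment of length $2\eps\tan\omega_*+o(\eps)$. Hence $P(F_\eps)<P(E)$ for small $\eps$, while $\mu(F_\eps)\ge\mu(E)$. This contradicts~\eqref{eq:I1} and completes the proof. \qed

\section{Classification of the extremals}\label{sec:class}

The next proof follows Talenti's argument~\cite{talenti}. We keep track of the isoperimetric deficit for later use.

\begin{proof}[Proof of Corollary~\ref{cor:ps}]
For $s>0$, let
\[
f(s)\coloneqq\inf\{\tau\ge0\mid\mu(\{u>\tau\})\le s\},\qquad E_s\coloneqq\{u>f(s)\},\qquad\Phi(s)\coloneqq\int_{E_s}|Du|^p\,d\mu .
\]
Then $u^\star(x)=f(\mu(B_{|x|}(0)))$, and $\Phi$ is bounded and non-decreasing. For $0<s_1<s_2$, the set $\{f(s_2)<u<f(s_1)\}$ has measure at most $s_2-s_1$. Also, $\mu(\{u>\tau\})>s_1$ for $\tau<f(s_1)$. Theorem~\ref{th:iso}, the coarea formula, and H\"older's inequality give
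\[
I(s_1)\big(f(s_1)-f(s_2)\big)\le\int_{f(s_2)}^{f(s_1)}P(\{u>\tau\})\,d\tau\le(s_2-s_1)^{1-\frac1p}\big(\Phi(s_2)-\Phi(s_1)\big)^{\frac1p}.
\]
Summing over disjoint intervals, we see that $f$ is locally absolutely continuous. With $g\coloneqq I|f'|$, the chain rule yields $\|Du^\star\|_{L^p(\mu)}=\|g\|_{L^p(0,+\infty)}$.

We now substitute $\tau=f(s)$ in the middle integral, divide by $s_2-s_1$, and let $s_2\to s_1$. This gives $P(E_s)|f'(s)|\le\Phi'(s)^{1/p}$ for almost every $s$ with $f'(s)\ne0$. At such points $\mu(E_s)=s$. Therefore
\begin{equation}\label{eq:ps}
\int_{\{g>0\}}g^p\big(1+\defi(E_s)\big)^p\,ds\le\int_0^{+\infty}\Phi'\,ds\le\|Du\|^p_{L^p(\mu)} .
\end{equation}
Since $\defi(E_s)\ge0$, the inequality follows.

If equality holds, then $\defi(E_s)=0$ for almost every $s\in\{g>0\}$. By the same substitution, $\defi(\{u>\tau\})=0$ for almost every $\tau\in(0,\operatorname{ess\,sup}u)$. By Theorem~\ref{th:iso} these superlevel sets are centered balls, so $u=u^\star$.
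\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ckn}]
Note that $(a,b)\ne(0,0)$ is equivalent to $(N,\alpha)\ne(n,1)$. Assume~\eqref{eq:FS}. By Corollary~\ref{cor:ps}, replacing $u$ with $|u|^\star$ does not increase the quotient in~\eqref{eq:ckn}. Hence the radial minimizers, which are the bubbles, are extremals.

If $u$ is any extremal, the equality case gives $|u|=|u|^\star$, so $|u|$ is a bubble. Then $u/|u|$ belongs to $W^{1,p}_{\loc}(\R^n\setminus\{0\})$ and takes only the values $\pm1$. It is therefore constant, and $u$ is a bubble.

Assume now that~\eqref{eq:FS} fails, that is, $\Xi<0$. Choose $\eta_i\in C^\infty_c((0,+\infty))$ with $0\le\eta_i\le1$, $|\eta_i'|\le C/\rho$, and $\eta_i=1$ in $[1/i,i]$. Since $|DU|^p\le C\rho^{p/(p-1)}$ and $N\ge2$, the function $\rho^{-2}|DU|^p$ is $\mu$-integrable. By dominated convergence,
\[
\int|DU|^p\Big[(p-1)(\eta_i')^2+\Xi\,\frac{\eta_i^2}{\rho^2}\Big]d\mu\to\Xi\int\frac{|DU|^p}{\rho^2}\,d\mu<0 .
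\]
For large $i$ and small $\eps\neq0$, the function $U_\eps$ of Lemma~\ref{lem:var} thus has a smaller quotient than $U$.
\end{proof}

\section{Stability results}\label{sec:stab}

In this section we prove Theorem~\ref{th:stab}. The optimality of the exponent in~\eqref{eq:stab-set} follows from point~(1) of Lemma~\ref{lem:var}. The constants $C$ below do not depend on the small parameter $\eps$.

\step{1}{A penalized problem}
By translation in $t$, it suffices to consider sets with $\mu(E)=\mu(B)$. For these, we define
\[
\cB(E)\coloneqq\int_E\tanh t\,d\mu-\int_B\tanh t\,d\mu=\int_{E\triangle B}|\tanh t|\,d\mu\le2\mu(B).
\]
For every $\lambda\in(0,1]$, splitting $E\triangle B$ along $|t|=\lambda$ gives $\cA(E)\le C\lambda+C\cB(E)/\lambda$. Thus $\cA(E)^2\le C\cB(E)$, and~\eqref{eq:stab-set} follows if we show that, for some $\eps>0$,
\begin{equation}\label{eq:pen}
P(E)-\eps\,\cB(E)^j\ge P(B)\quad\text{whenever }\mu(E)=\mu(B).
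\end{equation}

Suppose that~\eqref{eq:pen} fails for all $\eps\in(0,1)$. By Lemma~\ref{lem:comp}, the left-hand side has a minimizer $E_\eps$, and $E_\eps\ne B$. Since $\cB(E^\sharp)=\cB(E)$, we may take $E_\eps$ symmetrized. Moreover, $P(E_\eps)\le P(B)+C\eps$. Lemma~\ref{lem:comp} and Theorem~\ref{th:iso} then imply that $E_\eps\to B$ in $L^1(\mu)$ as $\eps\to0$.

\step{2}{Reduction to graphs}
We claim that $E_\eps$ satisfies~\eqref{eq:almost} with a constant independent of $\eps$. Since $P(E_\eps)\le C$, we only need to consider sets $F$ with $P(F)\le P(E_\eps)$ and $d\coloneqq\mu(E_\eps\triangle F)\le\mu(B)/2$. Choose $\tau$ such that $\mu(F+\tau)=\mu(B)$. Then $|\tau|\le Cd$, and so $P(F+\tau)\le P(F)+Cd$. Furthermore,
\[
|\cB(F+\tau)-\cB(E_\eps)|=\left|\int_Fe^{\gamma\tau}\tanh(t+\tau)\,d\mu-\int_{E_\eps}\tanh t\,d\mu\right|\le Cd .
\]
Comparing $E_\eps$ with $F+\tau$ proves the claim.

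By Lemma~\ref{lem:reg}, for small $\eps$ the set $E_\eps$ coincides in $\{|t|<2\}$ with $\{t<w_\eps\}$, where $w_\eps\to0$ in $C^1$. Let $O$ be either $E_\eps\cap\{t>1\}$ or $\{t<-1\}\setminus E_\eps$. Removing $O$ in the first case, or adding it in the second, lowers the perimeter by $P(O)$. Hence $I(\mu(O))\le P(O)\le C\mu(O)$. Since $\mu(O)\to0$ and $\sigma<1$, the set $O$ is null for small $\eps$. Thus $E_\eps=\{t<w_\eps\}$.

\step{3}{Use of the monotonicity identity}
We drop the subscript $\eps$. The function $w$ depends only on $\theta$ and is non-increasing. It is not constant, because $E\ne B$. By the Lagrange multiplier rule and elliptic regularity, $w$ is smooth and its generating curve solves~\eqref{eq:cmc} with
\[
\Lambda(t)=\Lambda_0+j\eps\,\cB(E)^{j-1}\tanh t,\qquad\Lambda_0\in\R .
\]
For small $\eps$, we have $|t|\le1$ and $0\le\psi\le\pi/4$ in $[0,L]$, and $L\le2\pi$.

We multiply~\eqref{eq:id2} by $\exp(-\int_0^s\chi)$, which lies between two positive constants, and integrate over $(0,L)$. By~\eqref{eq:ends}, $Y$ vanishes at both endpoints. By~\eqref{eq:G0}, $\chi G\ge c\psi^3$. We obtain
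\begin{equation}\label{eq:key}
\int_0^LW\big[\psi^3+(m-\alpha\beta)\psi\big]\,ds\le C\eps\,\cB(E)^{j-1}\int_0^LW\psi\,ds .
\end{equation}
If $j=1$, then $m-\alpha\beta>0$. As $\psi\not\equiv0$, inequality~\eqref{eq:key} is impossible for small $\eps$.

Let $j=2$, and set $X\coloneqq\int_0^LW\psi^2\,ds>0$. H\"older's inequality, applied on both sides of~\eqref{eq:key}, gives
\begin{equation}\label{eq:X}
X\le C\eps\,\cB(E).
\end{equation}
The function $v\coloneqq e^{\gamma w}-1$ has zero mean on $\Sp^m$, and $|dv/d\theta|\le C\psi$. By the Cauchy--Schwarz inequality,
\[
\sin^{m-1}\theta\,\big|v(\theta)-v(\tfrac\pi2)\big|^2\le CX\sin^{m-1}\theta\left|\int_\theta^{\pi/2}\frac{d\xi}{\sin^m\xi}\right|\le CX\left|\int_\theta^{\pi/2}\frac{d\xi}{\sin\xi}\right|.
\]
The last function is integrable on $(0,\pi)$. Therefore
\[
\cB(E)\le C\int_{\Sp^m}v^2\,d\omega\le C\int_{\Sp^m}\big|v-v(\tfrac\pi2)\big|^2\,d\omega\le CX,
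\]
which contradicts~\eqref{eq:X} for small $\eps$. This proves~\eqref{eq:pen}, and hence~\eqref{eq:stab-set}.

\step{4}{From sets to functions}
Let $\mathsf d\coloneqq\|Du\|^p_{L^p(\mu)}-S_{a,b}^p$. The left-hand side of~\eqref{eq:stab-fun} is bounded, so we may assume that $\mathsf d\le1$. We use the notation of Section~\ref{sec:class}, and set $A(s)\coloneqq\cA(E_s)$ where $g(s)>0$ and $A(s)\coloneqq0$ elsewhere. Since $\|g\|_{L^p}\ge S_{a,b}$, inequalities~\eqref{eq:ps} and~\eqref{eq:stab-set} give
\[
\int_0^{+\infty}g^pA^{2j}\,ds\le C\mathsf d\qquad\text{and}\qquad\int_0^{+\infty}g^p\,ds\le C .
\]
Using $A\le2$ if $p\ge2j$, and H\"older's inequality otherwise, we deduce that $\|Ag\|_{L^p}\le C\mathsf d^{1/\max\{2j,p\}}$.

On the other hand, the layer cake formula and the substitution $\tau=f(s)$ yield
\[
\big\|u^q-(u^\star)^q\big\|_{L^1(\mu)}=q\int_0^{+\infty}f^{q-1}\,sA\,|f'|\,ds=C\int_0^{+\infty}f^{q-1}s^{\frac1N}Ag\,ds .
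\]
Since $f$ is non-increasing and $\|f\|_{L^q}=1$, we have $sf(s)^q\le1$. It follows that $f^{q-1}s^{1/N}\le f^{q(p-1)/p}$. By H\"older's inequality, the last integral is at most $\|Ag\|_{L^p}$, and~\eqref{eq:stab-fun} follows. \qed

\section{Anisotropic symmetry breaking}\label{sec:anis}

We now prove Theorem~\ref{th:anis}. As $N\to+\infty$, symmetry would imply a logarithmic Sobolev inequality on the unit sphere of $H_0$. We show that this inequality fails when the unit ball of $H_0$ is a suitable approximation of a cube.

Put $M\coloneqq2n-1\ge5$, so that $\tau_n/(n-1)=2(M-1)/(M\log M)$. The function $M\log M-2(M-1)$ is increasing for $M\ge e$, and it is positive at $M=5$ because $\log5>8/5$. Hence $\tau_n<n-1$.

\step{1}{Expansion for large $N$}
Let $H_0$ be a norm which is smooth away from the origin and for which $\mathsf A\coloneqq\frac12\nabla^2H_0^2$ is positive definite. Let $H$ be its dual norm. The functions $H^2/2$ and $H_0^2/2$ are Legendre conjugates. Thus $H$ is smooth away from the origin and, where $H_0(x)=1$,
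\begin{equation}\label{eq:dual}
H(\nabla H_0)=1,\qquad\tfrac12(\nabla H^2)(\nabla H_0)=x,\qquad\tfrac12(\nabla^2H^2)(\nabla H_0)=\mathsf A^{-1}.
\end{equation}
For a $0$-homogeneous function $F$, let $\langle F\rangle$ be its mean over $\{H_0<1\}$. We set
\[
\Gamma(F)\coloneqq H_0^2\,\mathsf A^{-1}\nabla F\cdot\nabla F\qquad\text{and}\qquad\Ent(F^2)\coloneqq\langle F^2\log F^2\rangle-\langle F^2\rangle\log\langle F^2\rangle .
\]

Fix a positive, $0$-homogeneous $F\in C^1(\R^n\setminus\{0\})$, and define $\varphi$ by $e^\varphi=F^2/\langle F^2\rangle$. Given $u=f(H_0)\in\mathcal D^{1,p}_{a,b}$, let $\hat u\coloneqq f(H_0e^{-\varphi/\gamma})$. We change variables along each ray and use $n-bq=\gamma$ and $n-p-ap=\gamma(1-p/N)$. This gives $\|H_0^{-b}\hat u\|_{L^q}=\|H_0^{-b}u\|_{L^q}$ and
\[
\|H_0^{-a}H(\nabla\hat u)\|_{L^p}^p=K_N\,\|H_0^{-a}H(\nabla u)\|_{L^p}^p,\qquad K_N\coloneqq\Big\langle e^{(1-\frac pN)\varphi}\,H^p\Big(\nabla H_0-\frac{H_0\nabla\varphi}{\gamma}\Big)\Big\rangle .
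\]
Since $x\cdot\nabla\varphi=0$, formulas~\eqref{eq:dual} show that the factor $H^p$ in $K_N$ equals $1+\frac{p}{2\gamma^2}\Gamma(\varphi)+O(\gamma^{-3})$. Moreover, $\gamma^2=\tau N^2/(N-1)$. Therefore
\[
K_N=1+\frac{p}{N\langle F^2\rangle}\Big[\frac2\tau\,\langle\Gamma(F)\rangle-\Ent(F^2)\Big]+O(N^{-3/2}).
\]
The number $K_N$ does not depend on $f$, and the infimum among functions of $H_0$ is positive. It is thus enough to find $H_0$ and $F$ such that
\begin{equation}\label{eq:lsi}
2\langle\Gamma(F)\rangle<\tau\Ent(F^2).
\end{equation}

\step{2}{Choice of the norm}
We first take $H_0(x)=\|x\|_s\coloneqq(\sum_ix_i^s)^{1/s}$, where $s$ is a large even integer. Then $\mathsf A$ is positive definite away from the coordinate hyperplanes. Where $\|x\|_s=1$, we have
\[
\mathsf A_{ij}=(s-1)x_i^{s-2}\delta_{ij}-(s-2)x_i^{s-1}x_j^{s-1}.
\]
If $\xi\cdot x=0$, it follows that $(\mathsf A^{-1}\xi)_i=x_i^{2-s}\xi_i/(s-1)$. Let $y\coloneqq(x_1)_+^s/\|x\|_s^s$. Where $x_1>0$ and $\|x\|_s=1$, we have $\partial_iy=sx_i^{s-1}(\delta_{i1}-y)$. Hence
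\[
\Gamma(y)=\frac{s^2}{s-1}\,y(1-y)\quad\text{almost everywhere}.
\]

The mean of a $0$-homogeneous function can be computed with the probability density proportional to $e^{-\|x\|_s^s}$. Under this density, $x_1^s/\|x\|_s^s$ has the Beta distribution with parameters $1/s$ and $(n-1)/s$. Thus
\[
\langle y\rangle=\frac1{M+1}\qquad\text{and}\qquad\langle y(1-y)\rangle=\frac{n-1}{(M+1)(n+s)} .
\]
As $s\to+\infty$, the distribution of $y$ therefore concentrates at $0$ and $1$, with masses $M/(M+1)$ and $1/(M+1)$.

We choose $F\coloneqq1+(M-1)y$, as suggested by the extremal of the two-point logarithmic Sobolev inequality~\cite{dsc}. Then $\langle F^2\rangle\to M$ and
\[
\langle\Gamma(F)\rangle\to\frac{(n-1)(M-1)^2}{M+1},\qquad\Ent(F^2)\to\frac{M(M-1)\log M}{M+1}.
\]
Consequently $2\langle\Gamma(F)\rangle/\Ent(F^2)\to\tau_n<\tau$, and~\eqref{eq:lsi} holds for some $s$, which we now fix.

Finally, we keep $F$ and replace $H_0^2$ with $\|x\|_s^2+\eps|x|^2$. The matrix $\mathsf A$ becomes $\mathsf A+\eps\,\mathrm{Id}$, so Step~1 applies to the new norm. The function $\Gamma(F)$ increases at most by a factor $1+O(\eps)$, and the unit balls converge as $\eps\to0$. Hence~\eqref{eq:lsi} persists for small $\eps>0$. \qed

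\appendix

\section{Proof of Lemma~\ref{lem:var}}\label{app}

In the variables $(\rho,\omega)$, we have
\[
d\mu=\alpha^{-1}\rho^{N-1}\,d\rho\,d\omega\qquad\text{and}\qquad|Du|^2=\alpha^2(\partial_\rho u)^2+\rho^{-2}|\nabla_\omega u|^2 .
\]
The means of $\phi$, $\phi^2$, and $|\nabla_\omega\phi|^2$ over $\Sp^m$ are $0$, $1$, and $m$. Since $\phi$ is odd, all the spherical means below are even functions of $\eps$.

For point~(1), we have $\mu(B^\eps)=\mu(B)$ and $\mu(B^\eps\triangle B)=\alpha^{-1}|\eps|\int_{\Sp^m}|\phi|\,d\omega$. With $r\coloneqq(1+N\eps\phi)^{1/N}$,
\[
P(B^\eps)=\int_{\Sp^m}r^{N-1}\Big(1+\frac{|\nabla_\omega r|^2}{\alpha^2r^2}\Big)^{\frac12}d\omega=|\Sp^m|\Big(1-\frac{N-1}{2}\,\eps^2+\frac{m}{2\alpha^2}\,\eps^2+O(\eps^4)\Big).
\]

For point~(2), let $y\coloneqq\eta/\rho$ and $z\coloneqq\eta'+(N-1)y$, and set $r\coloneqq\rho(1+N\eps y\phi)^{1/N}$. Then
\[
r^{N-1}\partial_\rho r=\rho^{N-1}(1+\eps z\phi).
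\]
For small $\eps$, we may thus define $u_\eps$ by $u_\eps(r(\rho,\omega),\omega)=u(\rho)$. It is equimeasurable with $u$, because $\phi$ has zero mean. A change of variables gives
\[
\int|Du_\eps|^p\,d\mu=\int|Du|^p\,(1+\eps z\phi)^{1-p}\,(1+N\eps y\phi)^{\frac{p(N-1)}{N}}\Big(1+\frac{|\nabla_\omega r|^2}{\alpha^2r^2}\Big)^{\frac p2}d\mu .
\]
In the spherical mean of the product of the last three factors, the coefficient of $\eps^2$ is
\[
\frac p2\Big[(p-1)z^2-2(p-1)(N-1)yz+(N-1)\big(p(N-1)-N\big)y^2+\frac{m}{\alpha^2}\,y^2\Big].
\]
This equals $\frac p2\big[(p-1)(z-(N-1)y)^2+\Xi y^2\big]$, as claimed. The remainder is uniform, since $\eta$ has compact support. \qed

\end{document}
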